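\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exs}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\XX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\DD}{\mathfrak D}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ot}{\otimes}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\We}{{\textstyle\bigwedge}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
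\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\Im}{\operatorname{Im}}

\title[Stability conditions for transcendental K\"ahler classes]
{Stability conditions for transcendental K\"ahler classes on an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Bridgeland stability conditions on a complex abelian variety $A$ with central charge
$\int_A\exp(-\om)\ch$, where $\om$ is an arbitrary complexified K\"ahler class, algebraic or not.
In fact, $\om$ can be any point of a hermitian symmetric domain $SO^*(4n)/U(2n)$, $n=\dim A$,
which is open in $H^2(A,\C)$. The result holds in every dimension, for all abelian varieties with
complex multiplication and for the very general member of any family containing one.
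The proof passes through characteristic $p$: on a supersingular reduction all of $H^2$ becomes
algebraic, and our domain turns into the complexified ample cone. We also compute the phases
of semihomogeneous bundles and prove a transcendental inequality of Bogomolov--Gieseker type
for all semistable objects.
\end{abstract}
\maketitle

\centerline{\sc Introduction}

\medskip

Stability conditions were defined by Bridgeland \cite{Br1} as a mathematical model for the
stability of branes studied by Douglas \cite{Dou}. The physical input is a Ricci-flat K\"ahler
metric together with a $B$-field, and nothing requires their cohomology classes to be algebraic.
For a flat metric the central charge receives no corrections. So on a complex abelian variety $A$
every class $\om=B+i\kappa$, with $B\in H^{1,1}(A,\R)$ and $\kappa$ K\"ahler, should give a
stability condition on $D^b(A)$ with the central charge
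$$Z_\om(F)=\int_A\exp(-\om)\ch(F).$$

Polishchuk \cite{P} examined this prediction for $\om$ in the complexified ample cone
$D_A\subset\NS(A)\ot\C$. He showed that Lagrangian-invariant objects (LI-objects), such as
semihomogeneous bundles, have to be semistable, and he constructed their phases.
For ample classes the stability conditions themselves were obtained in \cite{Br2} for surfaces,
in \cite{MP,BMS} for threefolds, and by Liu \cite{Liu} for products of elliptic curves
(see also \cite{HS,LMPSZ}). Starting from Liu's theorem, Li \cite{Li} proved that every smooth
complex projective variety has a stability condition. This was extended to projective families
in \cite{LLL}, and Cheng \cite{Ch} established the full support property. In these works the
central charges are built from divisor classes, and further ones are reached by deformation.

The domain $D_A$ is usually a thin slice of the complexified K\"ahler cone, which has dimension
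$n^2$ for $n=\dim A$. The remaining directions do affect $Z_\om$, because powers of a
transcendental class pair nontrivially with algebraic cycles. For example, they detect cycles
that are not generated by divisors (see Sec.\ \ref{ex-sec}). The difficulty is that a
transcendental class offers no line bundles to tensor with and no divisors to restrict to.
For slope stability with respect to a K\"ahler class one uses Hermitian Yang--Mills metrics
instead, but we know of no comparable analytic tool for Bridgeland stability in higher dimensions.

Our main result (Thm.\ \ref{main-thm}) is that \emph{$Z_\om$ is the central charge of a
stability condition with the full support property for every complexified K\"ahler class $\om$,
provided $A$ has complex multiplication, or is a very general member of a family containing an
abelian variety with complex multiplication}. The second case includes every Shimura family of
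Hodge type, so all Mumford--Tate groups occur. We get more than was predicted: the
stability conditions form a holomorphic family over a tube domain
$$\DD_A\simeq SO^*(4n)/U(2n),$$
which is open in the whole of $H^2(A,\C)$ and meets $H^{1,1}(A)$ in the complexified K\"ahler cone.

The idea is to make $\om$ algebraic by reduction modulo $p$. The Hodge decomposition endows
$H^1(A,\C)$ with a quaternionic structure, and $\DD_A$ is the tube over the cone of positive
quaternionic hermitian forms. For a supersingular abelian variety $A_0$ the ample cone has
exactly this description. We show that if $A$ specializes to $A_0$, then the two cones can be
identified compatibly with the specialization of all algebraic cycles (Thm.\ \ref{compare-thm}).
It remains to construct stability conditions over the complexified ample cone of $A_0$ and to
lift them to characteristic zero.

The method does not settle the prediction for all flat tori. It says nothing about an abelian
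variety over $\ov{\Q}$ without a prime of supersingular reduction, or about non-algebraic tori.

Section \ref{prelim-sec} contains the linear algebra. In Section \ref{ss-sec} we treat
supersingular abelian varieties, by combining the results of \cite{Liu,LMPSZ} with rescaling by
isogenies, a device used in \cite{P,BMS,Li}. In Section \ref{spec-sec} we lift stability conditions
and compare the two cones. The lifting is a version of Langton's argument \cite{Lan}, which was
adapted to derived categories in \cite{AP}. Deformation results of this kind are announced in
\cite{LMPSZ}, and we claim no priority for this step; we prove the statement that we need.
Section \ref{main-sec} contains the main theorem and examples.

\medskip

\noindent
{\it Notations and conventions}. All functors are derived. We write $\NN(X)$ for the numerical
Grothendieck group of a smooth projective variety $X$. For an abelian variety $X$ over any
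algebraically closed field, $D_X\subset\NS(X)\ot\C$ is the set of classes with ample imaginary
part, $Z_\om$ is given by the above formula, and $[m]$ denotes multiplication by $m$.
The algebra of real quaternions is denoted by $\HH$.

\section{Preliminaries}\label{prelim-sec}

\subsection{Stability conditions}\label{stab-sec}

Let $v:K_0(X)\to\Lambda$ be a homomorphism to a lattice of finite rank, and let $|\cdot|$ be a
euclidean norm on $\Lambda\ot\R$. A \emph{stability} with respect to $v$ is a stability
condition $\si=(Z,P)$ on $D^b(X)$ in the sense of \cite{Br1}, such that $Z$ factors through $v$ and,
for some $C>0$,
\begin{equation}\label{support-eq}
|v(F)|\le C|Z(F)|\quad\text{for all semistable } F.
\end{equation}
It is \emph{numerical} if $v$ factors through $\NN(X)$, and \emph{full} if one can take
$\Lambda=\NN(X)$. Full stabilities form a complex manifold $\Stab(X)$, and $\si\mapsto Z$ is a
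local isomorphism to $\Hom(\NN(X),\C)$. A map to $\Stab(X)$ is continuous if the central
charges vary continuously and so do the slicings, with respect to the distance
$$d(P,P')=\inf\{\epsilon\ge0\ |\ P(t)\subset P'([t-\epsilon,t+\epsilon])\text{ for all }t\}$$
(see \cite[Sec.\ 6]{Br1}). The \emph{mass} of $F$ is $m(F)=\sum|Z(F_k)|$, where $F_k$ are the
Harder--Narasimhan (HN) factors of $F$. We will use three standard facts.

\begin{enumerate}
\item[(S1)] For an exact triangle $F'\to F\to F''$ one has $m(F)\le m(F')+m(F'')$
(see \cite[Prop.\ 3.3]{Ik}).
\item[(S2)] If $\si\in\Stab(X)$ satisfies \eqref{support-eq} with $\Lambda=\NN(X)$, then
$\Stab(X)\to\Hom(\NN(X),\C)$ has a continuous section through $\si$ over the ball
$\|W-Z\|<1/C$. This is \cite[Prop.\ A.5]{BMS}, applied to the form $C^2|Z(x)|^2-|x|^2$, which is
negative definite on $\ker W$ for all $W$ in the ball.
\item[(S3)] The locus in $\Stab(X)$ where a given object is stable is open
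(see \cite[Sec.\ 9]{Br2}).
\end{enumerate}

On an abelian variety every numerical stability is invariant under translations and under tensoring
with $\Pic^0$ (see \cite[Thm.\ 3.5.1]{P-const}, \cite[Rem.\ 2.24]{LMPSZ}). Also, by
\cite[Prop.\ 3.1.4]{P}, every LI-object is semistable for every full stability. This applies to
skyscraper sheaves $\OO_x$ and to simple semihomogeneous bundles.

\subsection{Quaternionic structures and the domain $\DD_A$}\label{quat-sec}

Let $V$ be a complex vector space of dimension $2n$. A \emph{quaternionic structure} on $V$ is an
antilinear map $j$ with $j^2=-1$. It makes $V$ a vector space over $\HH$, and it extends to an
antilinear automorphism of the algebra $\We V$, which is an involution on the even part.
Let $S(j)\subset\We^2V$ be the real subspace fixed by $j$, and set
$$S^+(j)=\Big\{\sum_{k=1}^n e_k\wedge je_k\ \Big|\ e_1,\ldots,e_n\text{ is an $\HH$-basis of }V\Big\}
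\subset S(j).$$
The map $1\ot j^{-1}:V\ot V\to V\ot\ov V$ identifies $S(j)$ with the space of $j$-invariant
hermitian tensors, and $S^+(j)$ with the open convex cone of positive definite ones.
Thus, $S(j)$ is the space of quaternionic hermitian $n\times n$ matrices, of dimension $n(2n-1)$.

The next lemma is a form of the conjugacy of Cartan involutions. Arguments of this type are
familiar from the theory of polarizations of Tannakian categories (see \cite[Sec.\ 4]{DM}).

\begin{lem}\label{cartan-lem}
Let $j,j'$ be quaternionic structures on $V$ such that $S^+(j)\cap S^+(j')\neq\emptyset$.
Then there exists $g\in\GL(V)$ such that $gjg^{-1}=j'$, and $g$ fixes every element of $\We V$
that is fixed by both $j$ and $j'$.
\end{lem}

\begin{proof}
Take $h$ in the intersection and write $h=\sum e_k\wedge je_k$. Let $\psi$ be the symplectic form
on $V$ dual to $h$, so that $\psi(e_k,je_l)=\delta_{kl}$ and $\psi(e_k,e_l)=\psi(je_k,je_l)=0$.
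Then $\langle u,w\rangle=\psi(u,jw)$ is the hermitian form for which the basis $(e_k,je_k)$ is
orthonormal. Since $\psi$ depends only on $h$, the form $\psi(u,j'w)$ is hermitian and positive
definite as well. It is equal to $\langle u,aw\rangle$, where $a=j^{-1}j'$. Hence $a$ is a positive
self-adjoint operator, and $a^s$ is defined for $s\in\R$.

We have $jaj^{-1}=j'j^{-1}=(j')^{-1}j=a^{-1}$, so $ja^sj^{-1}=a^{-s}$. For $g=a^{-1/2}$ this gives
$$gjg^{-1}=a^{-1/2}ja^{1/2}=ja=j'.$$
If $x\in\We V$ is fixed by $j$ and $j'$, then $ax=x$. Since $a$ acts on $\We V$ diagonalizably
with positive eigenvalues, it follows that $a^sx=x$ for all $s$.
\end{proof}

Now let $A$ be a complex abelian variety of dimension $n$. Put $V_A=H^1(A,\C)$, so that
$H^*(A,\C)=\We V_A$. Define $j_A$ by
$$j_A(x)=i^{p-q}\,\ov x\quad\text{for } x\in H^{p,q}(A).$$
This is a quaternionic structure on $V_A$, extended to $\We V_A$ as above. It fixes all real
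$(p,p)$-classes.

\begin{defi}
We set $S_A=S(j_A)$, $S_A^+=S^+(j_A)$ and
$$\DD_A=S_A+iS_A^+\subset H^2(A,\C).$$
\end{defi}

Being the tube over the cone of positive quaternionic hermitian matrices, $\DD_A$ is the hermitian
symmetric domain $SO^*(4n)/U(2n)$. In linear coordinates the elements of $S_A$ are
$$\frac i2\sum_{k,l}a_{kl}\,dz_k\wedge d\ov z_l+
\frac14\sum_{k,l}\big(b_{kl}\,dz_k\wedge dz_l-\ov b_{kl}\,d\ov z_k\wedge d\ov z_l\big),$$
where $a$ is hermitian and $b$ is skew-symmetric. The cone $S_A^+$ is given by the condition
$$\begin{pmatrix} a & b\\ -\ov b & \ov a\end{pmatrix}>0.$$
In particular, $S^+_A\cap H^{1,1}(A)$ is the K\"ahler cone. Hence $\DD_A\cap H^{1,1}(A)$ is the
complexified K\"ahler cone, and $\DD_A\cap(\NS(A)\ot\C)=D_A$.

\subsection{Cohomology of supersingular abelian varieties}\label{ss-coh-sec}

Let $k$ be an algebraically closed field of characteristic $p>0$. An abelian variety $A_0$ over $k$
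is \emph{supersingular} if it is isogenous to $E^n$, where $E$ is a supersingular elliptic curve.
Recall that $\End(E)\ot\R\simeq\HH$. Let $H_1,\ldots,H_n$ be the pull-backs of the class of a point
under the projections $E^n\to E$. We put
$$H=H_1+\ldots+H_n,\qquad H_J=\prod_{k\in J}H_k\ \text{ for } J\subset\{1,\ldots,n\}.$$
By \cite[Sec.\ 21]{Mum}, the space $\NS(E^n)\ot\R$ is identified with quaternionic hermitian
matrices, in such a way that $\sum t_kH_k$ is the diagonal matrix with entries $t_k$. Ample classes
are the positive definite matrices, and $f\in\End(E^n)\subset\Mat_n(\HH)$ acts by
$f^*x=\ov f^{\,t}xf$.

Fix a prime $\ell\ne p$, an embedding $\Q_\ell\to\C$ and a trivialization of $\Q_\ell(1)$. Set
$V_0=H^1(A_0,\Q_\ell)\ot_{\Q_\ell}\C$. Cycle classes then take values in $\We^{ev}V_0$.

\begin{lem}\label{ss-lem}
Let $A_0$ be supersingular.

\noindent
(i) There is a quaternionic structure $j_0$ on $V_0$ such that the cycle class map identifies
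$\NS(A_0)\ot\R$ with $S(j_0)$, and the ample cone with $S^+(j_0)$.

\noindent
(ii) The Chern character induces an isomorphism $\NN(A_0)\ot\C\simeq\We^{ev}V_0$. It takes
$\NN(A_0)\ot\Q$ to the $\Q$-span of products of divisor classes. In particular, all algebraic
classes are fixed by $j_0$.
\end{lem}

\begin{proof}
We can assume that $A_0=E^n$.

(i) The space $V_E=H^1(E,\Q_\ell)\ot\C$ is a two-dimensional complex representation of
$(\End(E)\ot\R)^{op}\simeq\HH$. So it has a quaternionic structure $j_E$ commuting with $\End(E)$.
Multiplying $j_E$ by a complex number of absolute value $1$, we can arrange that the class of a
point is $e\wedge j_Ee$ for some $e$. Let $j_0$ be the induced structure on $V_0=V_E^{\oplus n}$.
Then $H\in S^+(j_0)$.

The simple algebra $\Mat_n(\HH)=\End(E^n)\ot\R$ acts on $V_0$ commuting with $j_0$. By a dimension
count, it gives the entire centralizer of $j_0$. Therefore, the $\GL_n(\HH)$-orbit of $H$ in
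$\We^2V_0$ is $S^+(j_0)$. Its orbit in $\NS(E^n)\ot\R$ is the ample cone. Thus, the cycle class map
takes the ample cone onto $S^+(j_0)$, and $\NS(E^n)\ot\R$ onto $S(j_0)$. The last two spaces have
the same dimension.

(ii) By (i), the space $\We^{ev}V_0$ has a basis consisting of products of divisor classes. The Gram
matrix of the Poincar\'e pairing in this basis is rational and invertible. Any algebraic class has
rational pairings with the basis vectors, hence it is a rational combination of them. So the
algebraic classes span a $\Q$-form of $\We^{ev}V_0$ on which the pairing is nondegenerate.
\end{proof}

\section{Stabilities on supersingular abelian varieties}\label{ss-sec}

In this section all abelian varieties are supersingular, of dimension $n$ over $k$.

\subsection{Stabilities of type $\om$}

We say that a numerical stability on $D^b(X)$ is \emph{of type} $\om\in D_X$ if its central charge
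is $Z_\om$ and all $\OO_x$ are semistable of phase $0$. We rely on the following two results,
which hold over any algebraically closed field. (In the references the central charge has the
opposite sign and the points have phase $1$.)

\begin{thm}\label{known-thm}
(i) {\rm(\cite[Thm.\ 5.9]{Liu}, \cite[Thm.\ 4.5]{LMPSZ})} On $E^n$ there is a stability of type
$iH$ with respect to the homomorphism $F\mapsto(\int H_J\ch(F))_J\in\Z^{2^n}$.

\noindent
(ii) {\rm(\cite[Thm.\ 1.1]{LMPSZ})} Two numerical stabilities on $E^n$ with respect to the same $v$
coincide if they have the same central charge and give the same phase to skyscraper sheaves.
\end{thm}

For $\om=\beta+i\alpha\in D_X$ and $x\in\NN(X)\ot\R$ set
$$\|x\|_\om=\max\{|Z_{\om+\xi}(x)|\ |\ \xi\in\NS(X)\ot\R,\ \alpha\pm\xi\text{ are nef}\}.$$
By Lemma \ref{ss-lem}(ii), the classes $\exp(-\om-\xi)$, with $\xi$ in any neighborhood of $0$, span
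$\NN(X)\ot\C$. Hence $\|\cdot\|_\om$ is a norm. By compactness, it is bounded below by a fixed
euclidean norm when $\om$ stays in a compact subset of $D_X$. We call a stability of type $\om$
\emph{$C$-bounded} if $\|F\|_\om\le C|Z_\om(F)|$ for all semistable $F$. Such a stability is full.

\begin{lem}\label{oper-lem}
Let $(Z_\om,P)$ be a stability of type $\om$ on $X$. Each of the following is the slicing of a
stability of the indicated type:
\begin{enumerate}
\item[(a)] $\{F\ |\ F\ot L^{-1}\in P(t)\}$, of type $\om+c_1(L)$, for a line bundle $L$;
\item[(b)] $\{F\ |\ f_*F\in P(t)\}$, of type $f^*\om$, for an isogeny $f:X'\to X$;
\item[(c)] $\{F\ |\ [m]^*F\in P(t)\}$, of type $\om/m^2$, for an integer $m>0$.
\end{enumerate}
If the original stability is $C$-bounded, then so is the new one, with the same $C$.
\end{lem}

\begin{proof}
In case (a) we clearly get a slicing. Recall that $P$ is invariant under translations and under
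$\Pic^0(X)$. For such a slicing the preimage under the push-forward or the pull-back along an
isogeny is again a slicing. This is \cite[Prop.\ 3.1.1]{P}, which is valid in any characteristic,
applied to the functors $f^*$ and $[m]_*$, whose right adjoints are $f_*$ and $[m]^*$.

All three functors take $\OO_x$ to a sheaf of finite length, so $\OO_x$ remains semistable of
phase $0$. The other assertions follow from the identities
$$Z_\om(F\ot L^{-1})=Z_{\om+c_1(L)}(F),\qquad Z_\om(f_*F)=Z_{f^*\om}(F),$$
$$Z_\om([m]^*F)=m^{2n}Z_{\om/m^2}(F).$$
These hold for all $\om\in\NS(X)\ot\C$, so the same identities hold with $Z$ replaced by $\|\cdot\|$.
In case (c) we divide the central charge by $m^{2n}$.
\end{proof}

\begin{lem}\label{bounded-lem}
The stability $\si$ of Theorem \ref{known-thm}(i) is $C$-bounded for some $C$.
\end{lem}

\begin{proof}
Choose $C_0$ such that $|\int H_J\ch(F)|\le C_0|Z_{iH}(F)|$ for all $J$ and all $\si$-semistable $F$.
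Let $G\subset\GL_n(\HH)$ be the unitary group, i.e., the stabilizer of $H$. We claim that
\begin{equation}\label{unitary-eq}
\Big|\int u^*(H_J)\ch(F)\Big|\le C_0|Z_{iH}(F)|
\end{equation}
for all $u\in G$ and all $\si$-semistable $F$.

The Cayley transform shows that the elements of $G$ lying in $\End(E^n)\ot\Q$ are dense in $G$.
So we can assume that $f=mu$ is an isogeny for some integer $m>0$. Then $f^*H=m^2H$. Applying to
$\si$ the operations (b) and (c) of Lemma \ref{oper-lem}, we get another stability of type $iH$.
Both are stabilities with respect to $v=Z_{iH}:K_0(E^n)\to\Z[i]$, so they coincide by
Theorem \ref{known-thm}(ii). Thus, $f_*[m]^*F$ is $\si$-semistable, and
$$\Big|\int H_J\ch(f_*[m]^*F)\Big|\le C_0|Z_{iH}(f_*[m]^*F)|.$$
Since $f^*=[m]^*u^*$, this is \eqref{unitary-eq} multiplied by $m^{2n}$.

Now suppose $H\pm\xi$ are nef. By the spectral theorem, $\xi=u^*(\sum t_kH_k)$ with $u\in G$ and
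$|t_k|\le1$. Since $H_k^2=0$, we have
$$\exp(-iH-\xi)=u^*\prod_k\big(1-(i+t_k)H_k\big).$$
Hence \eqref{unitary-eq} gives $|Z_{iH+\xi}(F)|\le3^nC_0|Z_{iH}(F)|$.
\end{proof}

\subsection{The family over the complexified ample cone}

\begin{thm}\label{ss-thm}
Let $A_0$ be a supersingular abelian variety. There is a continuous map
$$D_{A_0}\to\Stab(A_0):\ \om\mapsto\si_\om=(Z_\om,P_\om),$$
where $\si_\om$ is of type $\om$, such that for every $\si_\om$-semistable $F$ and every nef class
$\eta\in\NS(A_0)\ot\R$ one has
\begin{equation}\label{BG-eq}
\Im\frac{\int\eta\exp(-\om)\ch(F)}{\int\exp(-\om)\ch(F)}\ge0.
\end{equation}
\end{thm}

\begin{proof}
First, assume that $A_0=E^n$. By Lemmas \ref{oper-lem} and \ref{bounded-lem}, there is a single
constant $C$ such that a $C$-bounded stability of type $\om$ exists for every
$$\om=(\beta+if^*H)/m^2,$$
where $\beta\in\NS(E^n)$, $f:E^n\to E^n$ is an isogeny and $m>0$. These points are dense in
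$D_{E^n}$, since every positive hermitian matrix has the form $\ov g^{\,t}g$ with $g\in\GL_n(\HH)$.

Take any $\om_0\in D_{E^n}$. For the above points near $\om_0$, the inequality \eqref{support-eq}
holds with a uniform constant. Applying (S2) at one such point close enough to $\om_0$, we get a
continuous family of full stabilities with central charges $Z_\om$ over a connected neighborhood
$U$ of $\om_0$ containing this point. The sheaves $\OO_x$ are semistable throughout this family.
Their phase is continuous on $U$, and it is an even integer because $Z_\om(\OO_x)=1$. So it is
identically $0$. By Theorem \ref{known-thm}(ii), these local families agree on overlaps, which
defines $\si_\om$. The same uniqueness and Lemma \ref{oper-lem} show that
\begin{equation}\label{equiv-eq}
F\in P_\om(t)\iff F\ot L\in P_{\om+c_1(L)}(t)\iff[m]^*F\in P_{m^2\om}(t).
\end{equation}

Let us prove \eqref{BG-eq}. The left-hand side for $F$ is a convex combination of the left-hand
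sides for its stable factors, so we can assume that $F$ is stable. By linearity and continuity in
$\eta$, we can also assume that $\eta=c_1(L)$ with $L$ very ample. By (S3), for small $s$ the object
$F$ is $\si_{\om-s\eta}$-stable, of some phase $t(s)$. The left-hand side of \eqref{BG-eq} is equal
to $\pi t'(0)$. For large $m$ put $F_m=[m]^*F$. Then \eqref{equiv-eq} gives
$$F_m\in P_{m^2\om}(t(0)),\qquad F_m\ot L\in P_{m^2\om}(t(m^{-2})).$$
A section of $L$ that is nonzero at some point of the support of $F_m$ gives a nonzero morphism
$F_m\to F_m\ot L$. Hence $t(0)\le t(m^{-2})$ for all large $m$, and $t'(0)\ge0$.

In general, choose an isogeny $f:A_0\to E^n$. It induces bijections $f^*$ between the complexified
ample cones and between the nef cones. Define $\si_{f^*\om}$ from $\si_\om$ by
Lemma \ref{oper-lem}(b). This stability is full. Since $f_*$ preserves HN filtrations, the
operation does not increase the distance between slicings, so the new family is continuous.
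The inequality \eqref{BG-eq} for $F$ is the same inequality for $f_*F$.
\end{proof}

\section{Specialization}\label{spec-sec}

\subsection{Lifting stabilities to the generic fiber}

Let $R$ be a complete discrete valuation ring with a uniformizer $\varpi$, an algebraically closed
residue field $k$, and a fraction field $K$ of characteristic zero. Let $\XX$ be a smooth projective
scheme over $R$ with special fiber $\iota:X_0\to\XX$. For $F\in D^b(\XX)$ we write $F_0=\iota^*F$,
and we call $F$ a \emph{model} of its generic fiber $F_K$. Every object of $D^b(X_K)$ has a model, and
$\Hom(F_K,G_K)=\Hom(F,G)\ot_RK$.

The integral closure $R'$ of $R$ in a finite extension of $K$ is again a complete discrete valuation
ring with residue field $k$. Every object of $D^b(X_{\ov K})$ has a model over some $R'$. The rule
$[F_{\ov K}]\mapsto[F_0]$ defines the usual specialization homomorphism
$\spe:K_0(X_{\ov K})\to K_0(X_0)$.

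\begin{thm}\label{lift-thm}
Let $(Z,P)$ be a stability on $D^b(X_0)$ with respect to $v$. Let
$\wt P(t)\subset D^b(X_{\ov K})$ consist of the objects that have a model $F$ over some $R'$ with
$F_0\in P(t)$. Then $(Z\circ\spe,\wt P)$ is a stability with respect to $v\circ\spe$. For two
stabilities on $D^b(X_0)$ one has $d(\wt P,\wt P')\le d(P,P')$.
\end{thm}

The main point is that, for a suitable model, the first HN factor of the special fiber lifts.

\begin{lem}\label{langton-lem}
Suppose a nonzero object of $D^b(X_K)$ has a model whose special fiber lies in $P([a,b])$ and has
mass at most $M$. Then it has a model $F$ with the same two properties, together with a morphism
$G\to F$ in $D^b(\XX)$, such that $G_0\to F_0$ is the first step of the HN filtration of $F_0$.
\end{lem}

\begin{proof}
Consider all models $F$ with the two stated properties. For each of them let
$$T\to F_0\to Q$$
be the exact triangle in which $T$ is the HN factor of maximal phase $t$. Since $|Z(T)|\le M$,
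the inequality \eqref{support-eq} leaves finitely many possibilities for $v(T)$. Since also
$t\in[a,b]$, the pair $(t,|Z(T)|)$ takes finitely many values. Call $F$ \emph{minimal} if this pair
is lexicographically the smallest possible.

Let $F$ be minimal. Define a new model $F'$ by the exact triangle $F'\to F\to\iota_*Q$. The normal
bundle of $X_0$ is trivial, so there is an exact triangle $Q[1]\to\iota^*\iota_*Q\to Q$. The
octahedron axiom for $F_0\to\iota^*\iota_*Q\to Q$ gives an exact triangle
\begin{equation}\label{modif-eq}
Q\to F'_0\to T,
\end{equation}
such that $F'_0\to F_0$ is the composition $F'_0\to T\to F_0$. By (S1), we have
$m(F_0')\le m(Q)+m(T)\le M$. Also, $F'_0\in P([a,t])$. By minimality of $F$, the first HN factor
$T'$ of $F'_0$ has phase exactly $t$.

We claim that the composition $T'\to F'_0\to T$ is an isomorphism. Let $N$ be its kernel in the
abelian category $P(t)$. By \eqref{modif-eq}, the map $N\to F'_0$ factors through $Q$, whose phases
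are smaller than $t$. So this map is zero. But $\Hom(N,T')\to\Hom(N,F'_0)$ is injective, hence $N=0$.
Minimality of $F$ gives $|Z(T')|\ge|Z(T)|$, and the claim follows. In particular, $F'$ is again minimal.

Iterating, we get a sequence of models
$$\ldots\to F^{(2)}\to F^{(1)}\to F^{(0)}=F.$$
Each map $F^{(r+1)}_0\to F^{(r)}_0$ factors through the first HN factor $T^{(r)}$ of $F^{(r)}_0$,
and the induced maps $T^{(r+1)}\to T^{(r)}$ are isomorphisms. Therefore, for every $Y\in D^b(X_0)$,
\begin{equation}\label{pro-eq}
\varprojlim\Hom(Y,F^{(r)}_0)\simeq\Hom(Y,T),\qquad{\varprojlim}^1\Hom(Y,F_0^{(r)})=0.
\end{equation}
Let $G$ be the homotopy limit of the $F^{(r)}$ in the unbounded derived category $D_{qc}(\XX)$.
For every $W\in D_{qc}(\XX)$ we have the exact sequence
\begin{equation}\label{milnor-eq}
0\to{\varprojlim}^1\Hom(W[1],F^{(r)})\to\Hom(W,G)\to\varprojlim\Hom(W,F^{(r)})\to0.
\end{equation}

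Let $W=\OO(d)[-q]$ with $d,q\in\Z$. Since $\iota_*\OO_{X_0}$ is perfect, there is an isomorphism of functors
$$\Hom(W_0,\iota^*(-))\simeq\Hom(W\ot(\iota_*\OO_{X_0})^\vee,-).$$
Applying \eqref{milnor-eq} to $W\ot(\iota_*\OO_{X_0})^\vee$ and using \eqref{pro-eq}, we see that
the composition $G_0\to F_0^{(1)}\to T$ induces an isomorphism on $\Hom(W_0,-)$. The objects $W_0$
generate $D_{qc}(X_0)$, so $G_0\simeq T$, compatibly with the maps to $F_0$.

It remains to check that $G\in D^b(\XX)$. Recall that derived $\varpi$-complete $R$-modules are closed
under products, kernels, cokernels and extensions, and that such a module $N$ vanishes if $N=\varpi N$
(see \cite[More on Algebra, Derived completion]{St}). It follows that such a module is finitely
generated whenever $N/\varpi N$ is finite-dimensional. The modules $\Hom(W,F^{(r)})$ are finitely
generated, hence derived complete. By \eqref{milnor-eq}, the module $\Hom(W,G)$ is derived complete
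as well. Its reduction modulo $\varpi$ embeds into $\Hom(W_0,T)$. So $\Hom(W,G)$ is finitely generated,
and for a fixed $d$ it vanishes for all but finitely many $q$. In other words, $R\Gamma(G(-d))$ is a
perfect complex of $R$-modules for every $d$. Embedding $\XX$ into a projective space over $R$ and
using Beilinson's resolution of the diagonal, we conclude that $G$ has bounded coherent cohomology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift-thm}]
Let $F,G\in D^b(\XX)$ satisfy $F_0\in P(t)$ and $G_0\in P(t')$, where $t>t'$. The finitely generated
$R$-module $\Hom(F,G)$ reduces modulo $\varpi$ to a subspace of $\Hom(F_0,G_0)=0$, so it is zero.
The same applies over each $R'$, and any two models can be pulled back to a common $R'$.
Hence $\Hom(\wt P(t),\wt P(t'))=0$.

Next, we claim that if $F_0\in P([a,b])$, then $F_{\ov K}$ has a filtration with factors in
$\wt P(t_1),\ldots,\wt P(t_s)$, where
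\begin{equation}\label{range-eq}
b\ge t_1>\ldots>t_s\ge a.
\end{equation}
By \eqref{support-eq}, nonzero objects of $D^b(X_0)$ have mass at least some $\delta>0$. We use
induction on $\lfloor m(F_0)/\delta\rfloor$. If $F_0=0$, then $F=0$ since $\XX$ is proper. There is
nothing to prove if $F_K=0$. Otherwise, replace $F$ by the model given by Lemma \ref{langton-lem},
and let $t_1\in[a,b]$ be the phase of $G_0$. The special fiber of the cone of $G\to F$ has phases in
$[a,t_1)$ and mass at most $m(F_0)-\delta$. The induction hypothesis applies to this cone, and the
claim follows. The same argument works over each $R'$, so $\wt P$ is a slicing.

A nonzero object of $\wt P(t)$ specializes to the class of a nonzero object of $P(t)$. This gives
both the compatibility with $Z\circ\spe$ and the inequality \eqref{support-eq}. Finally, if
$P(t)\subset P'([t-\epsilon,t+\epsilon])$, then \eqref{range-eq} for $P'$ shows that
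$\wt P(t)\subset\wt P'([t-\epsilon,t+\epsilon])$.
\end{proof}

\subsection{Supersingular specializations}

\begin{defi}
Let $A$ and $A'$ be abelian varieties over algebraically closed fields $L$ and $k$, where $L$ has
characteristic zero. We write $A\rightsquigarrow A'$ if there exist a complete discrete valuation
ring $R$ with residue field $k$ and fraction field $K$, a projective abelian scheme $\cA$ over $R$ with
special fiber $A'$, and an isomorphism of fields $\ov K\simeq L$ taking $\cA_{\ov K}$ to $A$.
A \emph{supersingular specialization} of $A$ is a finite chain
$A\rightsquigarrow\ldots\rightsquigarrow A_0$ with $A_0$ supersingular.
\end{defi}

No continuity is required of the isomorphism of fields. It induces an isomorphism of schemes, and this
is enough to transport derived categories, stabilities and \'etale cohomology.

\begin{prop}\label{exist-prop}
(i) A complex abelian variety with complex multiplication has a supersingular specialization.

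\noindent
(ii) Let $\cA\to S$ be a projective abelian scheme over an irreducible complex variety. If one fiber
has a supersingular specialization, then so does the very general fiber.
\end{prop}

\begin{proof}
(i) This is classical. The variety $A$ has a model over a number field $L_1\subset\C$ with good
reduction everywhere \cite{ST}. Let $M$ be a Galois CM-field containing the CM-fields of the simple
factors of $A$. Choose a prime $p$, unramified in $M$, whose Frobenius is the complex conjugation.
Then every prime over $p$ in each of these CM-fields is stable under conjugation. By the
Shimura--Taniyama formula \cite[Lem.\ 5]{Tate}, all slopes of the reduction at a prime
$\mathfrak p\,|\,p$ of $L_1$ are equal to $1/2$. So the reduction is supersingular
\cite[Thm.\ 4.2]{Oort}. Let $R$ be the completed strict henselization of the ring of integers of $L_1$
at $\mathfrak p$. The fields $\ov K$ and $\C$ are algebraically closed, of transcendence degree
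$2^{\aleph_0}$ over $L_1$. Hence they are isomorphic over $L_1$.

(ii) Let $s_1$ be the given point of $S$. The family descends to a variety $S_0$ over a countable
algebraically closed field $k_0\subset\C$. A very general point $s\in S(\C)$ lies over the generic
point of $S_0$, and we can assume that $s\neq s_1$. Choose an irreducible curve in $S$ through $s$
and $s_1$. Its generic point also lies over the generic point of $S_0$. Let $R\simeq\C[[\varpi]]$ be
the completed local ring of its normalization at a point over $s_1$. We get two embeddings of
$k_0(S_0)$, one into $\ov K$ and one, given by $s$, into $\C$. As in (i), they differ by an isomorphism
$\ov K\simeq\C$. Thus, $\cA_s\rightsquigarrow\cA_{s_1}$.
\end{proof}

\begin{rem}
Every Shimura family of Hodge type has a fiber with complex multiplication \cite{Mum2}, so
Proposition \ref{exist-prop} applies to its very general member. The argument in (i) also applies to
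any abelian variety over $\ov\Q$ with a prime of supersingular reduction. By \cite{Elk}, this includes
all powers of an elliptic curve defined over a number field with a real place.
\end{rem}

\subsection{Identifying $\DD_A$ with a complexified ample cone}

Given a supersingular specialization of $A$, we denote by $\spe:K_0(A)\to K_0(A_0)$ the composition
of the specialization maps along the chain.

\begin{thm}\label{compare-thm}
Let $A$ be a complex abelian variety with a supersingular specialization $A_0$. There is an isomorphism
of graded algebras
$$\Theta:H^{ev}(A,\C)\to\NN(A_0)\ot\C,$$
compatible with integration, such that

\noindent
(i) $\Theta(\ch(x))=\ch(\spe(x))$ for all $x\in K_0(A)$;

\noindent
(ii) $\Theta$ takes $S_A$ onto $\NS(A_0)\ot\R$, and $S_A^+$ onto the ample cone.

\noindent
Consequently, $\Theta(\DD_A)=D_{A_0}$, and $Z_\om=Z_{\Theta(\om)}\circ\spe$ for all $\om\in\DD_A$.
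\end{thm}

\begin{proof}
We use the notation of Sec.\ \ref{ss-coh-sec}, transporting the standard trivialization of
$\Q_\ell(1)$ over $\C$ along the chain. The comparison of Betti and \'etale cohomology, followed by
smooth proper base change, gives an isomorphism $\theta:V_A\to V_0$. Its extension to the exterior
algebras satisfies $\theta(\ch(x))=\ch(\spe(x))$. There is no reason for $\theta$ to respect the
quaternionic structures, so we are going to correct it.

Put $j'=\theta^{-1}j_0\theta$, where $j_0$ is given by Lemma \ref{ss-lem}. An algebraic class on $A$
is fixed by $j_A$, being real of type $(p,p)$. It is also fixed by $j'$, since $\theta$ takes it to
an algebraic class on $A_0$. Now let $h$ be the class of a very ample divisor on $A$. It is a
K\"ahler class, so $h\in S^+(j_A)$. Its specialization is an effective divisor class with positive
top self-intersection, and on an abelian variety such a class is ample. So $h\in S^+(j')$ as well.

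By Lemma \ref{cartan-lem}, there is $g\in\GL(V_A)$ that fixes all algebraic classes and satisfies
$gj_Ag^{-1}=j'$. Let $\Theta$ be induced by $\theta g$, where we identify $\We^{ev}V_0$ with
$\NN(A_0)\ot\C$ by Lemma \ref{ss-lem}(ii). Then (i) holds. Applying it to the class of a point, we get
the compatibility with integration. Since $\theta g$ intertwines $j_A$ with $j_0$, assertion (ii)
follows from Lemma \ref{ss-lem}(i).
\end{proof}

\section{Stabilities associated with K\"ahler classes}\label{main-sec}

\subsection{The family over $\DD_A$}

For $\gamma\in\NS(A)\ot\Q$ we denote by $V_\gamma$ a simple semihomogeneous bundle with
$c_1/\rk=\gamma$. Recall that $\ch(V_\gamma)=\rk(V_\gamma)\exp(\gamma)$.

\begin{thm}\label{main-thm}
Let $A$ be a complex abelian variety of dimension $n$ that has a supersingular specialization.
For example, $A$ can be any abelian variety with complex multiplication, or the very general member
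of an irreducible family of polarized abelian varieties containing one. Then there is a holomorphic map
$$\DD_A\to\Stab(A):\ \om\mapsto\si_\om,$$
where $\si_\om$ has the central charge $Z_\om$. In particular, every complexified K\"ahler class
defines a full stability on $D^b(A)$. This family has the following properties.

\noindent
(i) Every LI-object is $\si_\om$-semistable, and $\OO_x$ has phase $0$. If $\om=B+i\kappa$ is a
complexified K\"ahler class, then the phase of $V_\gamma$ is
\begin{equation}\label{phase-eq}
-\frac n2+\frac1\pi\sum_{k=1}^n\arctan\lambda_k,
\end{equation}
where $\lambda_1,\ldots,\lambda_n$ are the eigenvalues of the hermitian form $\gamma-B$ with respect
to $\kappa$.

\noindent
(ii) For every $\si_\om$-semistable $F$ and every $\eta$ in the closure of $S_A^+$, in particular for
every K\"ahler class $\eta$, one has
$$\Im\Big(\ov{Z_\om(F)}\cdot\int_A\eta\exp(-\om)\ch(F)\Big)\ge0.$$
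\end{thm}

\begin{proof}
The examples are provided by Proposition \ref{exist-prop}. Choose a supersingular specialization
$A_0$ and an isomorphism $\Theta$ as in Theorem \ref{compare-thm}. For $\om\in\DD_A$ we have
$\Theta(\om)\in D_{A_0}$, so Theorem \ref{ss-thm} gives a full stability $\si_{\Theta(\om)}$ on $A_0$.
Applying Theorem \ref{lift-thm} at each step of the chain, we obtain a stability $\si_\om$ on $A$ with
respect to the composition
$$v:K_0(A)\xrightarrow{\ \spe\ }K_0(A_0)\to\NN(A_0).$$
Its central charge is $Z_{\Theta(\om)}\circ\spe=Z_\om$.

By Theorem \ref{compare-thm}(i), the kernel of $v$ is the kernel of $\ch:K_0(A)\to H^*(A,\Q)$.
Homological and numerical equivalence agree on complex abelian varieties \cite{Lie}. Hence $v$ induces
an embedding $\NN(A)\to\NN(A_0)$, and $\si_\om$ is full. Theorems \ref{ss-thm} and \ref{lift-thm} show
that the slicing depends continuously on $\om$. Since $Z_\om$ is polynomial in $\om$, the map
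$\om\mapsto\si_\om$ is holomorphic.

(i) LI-objects are semistable because $\si_\om$ is full. At each step of the chain a point extends to
a section over some $R'$, so $\OO_x$ has a model whose special fiber is a skyscraper sheaf.
Thus, $\OO_x$ has phase $0$. Next,
$$Z_{B+i\kappa}(V_\gamma)=\rk(V_\gamma)\cdot\int_A\frac{\kappa^n}{n!}\cdot\prod_{k=1}^n(\lambda_k-i).$$
So the phase of $V_\gamma$ differs from \eqref{phase-eq} by an even integer. By continuity, this integer
is constant on the complexified K\"ahler cone. Since $\Hom(V_\gamma,\OO_x)\ne0$ and
$\Hom(\OO_x,V_\gamma[n])\ne0$, the phase always lies in $[-n,0]$. On the other hand, as $B$ varies,
the expression \eqref{phase-eq} takes every value in $(-n,0)$. Hence the integer is zero.

(ii) By construction, $\spe[F]$ is the class of a $\si_{\Theta(\om)}$-semistable object on $A_0$.
The class $\Theta(\eta)$ is nef. It remains to apply \eqref{BG-eq} and Theorem \ref{compare-thm}.
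\end{proof}

\begin{rem}
For $\om\in D_A$ the formula \eqref{phase-eq} agrees with the phase function of \cite[Thm.\ 3.3.2(iii)]{P}.
In general, $\sum\arctan\lambda_k$ is the angle in the deformed Hermitian Yang--Mills equation
(see \cite{JY}) for the projectively flat connection on $V_\gamma$, the flat metric $\kappa$ and the
$B$-field $B$. So the phases obtained in characteristic $p$ are the ones predicted by the metric.
\end{rem}

\subsection{Central charges that do not come from divisors}\label{ex-sec}

In the following examples we put $\theta_{kl}=\frac i2\,dz_k\wedge d\ov z_l$.

\begin{exs}
1. Let $A$ be a simple abelian variety with complex multiplication, or a very general abelian variety
with real multiplication by a field of degree $n$. In coordinates diagonalizing the endomorphisms,
$\NS(A)\ot\R$ consists of the classes $x=\sum x_k\theta_{kk}$. For $\om=\sum\Omega_{kl}\theta_{kl}$ we have
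$$Z_\om(\exp(x))=c\cdot\det\big(\operatorname{diag}(x_1,\ldots,x_n)-\Omega\big),$$
where $c>0$ is a constant. The points of $D_A$ correspond to diagonal $\Omega$, so they give only
products of linear forms. Theorem \ref{main-thm} gives a stability for every complex matrix $\Omega$
with $(\Omega-\Omega^*)/2i>0$.

\medskip

\noindent
2. Let $A$ be a very general abelian variety of Weil type, of dimension $n=2m\ge4$, for an imaginary
quadratic field $M$. Choose coordinates in which the polarization is $h=\sum\theta_{kk}$, and $M$ acts on
$z_1,\ldots,z_m$ through one complex embedding and on the other coordinates through its conjugate. Set
$$\nu=\sum_{k=1}^m\theta_{k,m+k},\qquad w=\nu^m/m!.$$
By \cite{Weil}, the Hodge classes on $A$ span the same space as the powers of $h$ and the Weil classes
$w$, $\ov w$. The unit circle in $M\ot\R$ acts on $h$ with weight $0$ and on $\nu$ with weight $2$.
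So for $0<r<m$ the classes $h^s\nu^r$ are orthogonal to all Hodge classes. Since $hw=0$, we get
$$Z_{ih+t\nu}(F)=Z_{ih}(F)+(-t)^m\int_Aw\ch(F).$$
The class $ih+t\nu$ is a complexified K\"ahler class exactly when $|t|<2$. Therefore,
$$Z_{ih}+\lambda\int_Aw\ch$$
is the central charge of a full stability for every $\lambda\in\C$ with $|\lambda|<2^m$. For $m=2$
the Weil classes are algebraic by a theorem of Markman \cite{Mar}, so these central charges are pairwise
distinct. However, they all agree on the subring generated by divisors, and by \eqref{phase-eq} the
corresponding stabilities give the same phase to each $V_\gamma$.
\end{exs}

\begin{thebibliography}{99}
\bibitem{AP} D.~Abramovich, A.~Polishchuk, {\it Sheaves of t-structures and valuative criteria for stable complexes}, J. Reine Angew. Math. 590 (2006), 89--130.
\bibitem{BMS} A.~Bayer, E.~Macr\`i, P.~Stellari, {\it The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. 206 (2016), 869--933.
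\bibitem{Br1} T.~Bridgeland, {\it Stability conditions on triangulated categories}, Ann. Math. 166 (2007), 317--345.
\bibitem{Br2} T.~Bridgeland, {\it Stability conditions on $K3$ surfaces}, Duke Math. J. 141 (2008), 241--291.
\bibitem{Ch} Y.~Cheng, {\it A remark on the full support property}, arXiv:2608.14540.
\bibitem{DM} P.~Deligne, J.~S.~Milne, {\it Tannakian categories}, in Lecture Notes in Math. 900, Springer, 1982, 101--228.
\bibitem{Dou} M.~R.~Douglas, {\it Dirichlet branes, homological mirror symmetry, and stability}, Proceedings of the ICM (Beijing, 2002), Vol. III, 395--408.
\bibitem{Elk} N.~Elkies, {\it Supersingular primes for elliptic curves over real number fields}, Compositio Math. 72 (1989), 165--172.
\bibitem{HS} F.~Haiden, B.~Sung, {\it The stability manifold of $E\times E\times E$}, arXiv:2410.08028.
\bibitem{Ik} A.~Ikeda, {\it Mass growth of objects and categorical entropy}, Nagoya Math. J. 244 (2021), 136--157.
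\bibitem{JY} A.~Jacob, S.-T.~Yau, {\it A special Lagrangian type equation for holomorphic line bundles}, Math. Ann. 369 (2017), 869--898.
\bibitem{Lan} S.~Langton, {\it Valuative criteria for families of vector bundles on algebraic varieties}, Ann. Math. 101 (1975), 88--110.
\bibitem{Li} C.~Li, {\it A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.
\bibitem{LLL} C.~Li, Zhiyu Liu, Ziqi Liu, E.~Macr\`i, A.~Perry, P.~Stellari, X.~Zhao, {\it Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.
\bibitem{LMPSZ} C.~Li, E.~Macr\`i, A.~Perry, P.~Stellari, X.~Zhao, {\it Stability conditions on products of curves and Hilbert schemes of surfaces}, arXiv:2512.14207.
\bibitem{Lie} D.~Lieberman, {\it Numerical and homological equivalence of algebraic cycles on Hodge manifolds}, Amer. J. Math. 90 (1968), 366--374.
\bibitem{Liu} Y.~Liu, {\it Stability conditions on product varieties}, J. Reine Angew. Math. 770 (2021), 135--157.
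\bibitem{MP} A.~Maciocia, D.~Piyaratne, {\it Fourier--Mukai transforms and Bridgeland stability conditions on abelian threefolds II}, Internat. J. Math. 27 (2016), 1650007.
\bibitem{Mar} E.~Markman, {\it Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds}, arXiv:2502.03415.
\bibitem{Mum} D.~Mumford, Abelian varieties, Oxford Univ. Press, 1974.
\bibitem{Mum2} D.~Mumford, {\it A note of Shimura's paper ``Discontinuous groups and abelian varieties''}, Math. Ann. 181 (1969), 345--351.
\bibitem{Oort} F.~Oort, {\it Subvarieties of moduli spaces}, Invent. Math. 24 (1974), 95--119.
\bibitem{P-const} A.~Polishchuk, {\it Constant families of t-structures on derived categories of coherent sheaves}, Moscow Math. J. 7 (2007), 109--134.
\bibitem{P} A.~Polishchuk, {\it Phases of Lagrangian-invariant objects in the derived category of an abelian variety}, Kyoto J. Math. 54 (2014), 427--482.
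\bibitem{ST} J.-P.~Serre, J.~Tate, {\it Good reduction of abelian varieties}, Ann. Math. 88 (1968), 492--517.
\bibitem{St} The Stacks Project, {\tt stacks.math.columbia.edu}.
\bibitem{Tate} J.~Tate, {\it Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini}, S\'eminaire Bourbaki (1968/69), Exp. 352.
\bibitem{Weil} A.~Weil, {\it Abelian varieties and the Hodge ring}, Collected Papers, Vol. III, Springer, 1979, 421--429.
\end{thebibliography}
\end{document}
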